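\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{examples}[theorem]{Examples}
\numberwithin{equation}{section}

\newcommand\Z{\mathbb{Z}}
\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\D{\mathcal{D}}
\newcommand\cH{\mathcal{H}}
\newcommand\cL{\mathcal{L}}
\newcommand\cM{\mathcal{M}}
\newcommand\cN{\mathcal{N}}
\newcommand\cT{\mathcal{T}}
\DeclareMathOperator\dist{dist}
\DeclareMathOperator\codim{codim}
\DeclareMathOperator\diag{diag}

\begin{document}

\title[Bimodal bases in several variables]{Bimodal orthonormal bases in several variables and the non-existence of curvelet bases}
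\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct in every dimension $d$ an orthonormal basis of $L^2(\R^d)$ each element of which is a sum of two time-frequency shifts of test functions from a fixed finite set. The Wilson bases of comparable localization known so far have $2^d$ frequency peaks. The construction rests on two complemented embeddings coming from Gabor systems and a finite form of the Pe\l czy\'nski decomposition method. We also show that for $d\geq 2$ the two peaks cannot be opposite to each other, and that peaks governed by a finite symmetry group require a group of order at least $2^d$. Finally, we prove that no Riesz basis of $L^2(\R^2)$ consists of parabolic molecules, such as well-localized curvelets or shearlets.
\end{abstract}
\maketitle

\section{Introduction}
The search for bases that are well localized in both time and frequency is one of the oldest themes of time-frequency analysis, and it has been shaped by the Balian--Low theorem and by Wilson's way around it \cite{W,DJJ}.

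Let $s>0$. We call a family $(\psi_j)_{j\in J}$ in $L^2(\R^d)$ \emph{localized of order $s$ with peaks $P_j$}, where the $P_j\subset\R^d$ are finite sets, if there are $x_j\in\R^d$ such that
\begin{equation}\label{loc}
\sup_{j\in J}\left(\int_{\R^d}|x-x_j|^{2s}|\psi_j(x)|^2dx+\int_{\R^d}\dist(\xi,P_j)^{2s}|\widehat{\psi}_j(\xi)|^2d\xi\right)<\infty .
\end{equation}
The family is \emph{bimodal} if each $P_j$ has at most two points. Gr\"ochenig and Malinnikova \cite{GM} showed that a Riesz basis with a single peak cannot be localized of order $s>d$, whereas the order $s=d$ is reached by a construction going back to Bourgain \cite{Bou}. On the line, Wilson \cite{W} proposed to allow the two peaks $\pm\xi_j$, and Daubechies, Jaffard and Journ\'e \cite{DJJ} obtained such orthonormal bases that are localized of every order. These bases yield explicit sequence space representations of many function spaces \cite{G,BDN}.

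In $d$ variables, tensor products of Wilson bases have $2^d$ peaks, so that a single plane wave is mixed with its mirror images in all coordinate hyperplanes. Whether this can be avoided is the question behind the work of Bownik, Jakobsen, Lemvig and Okoudjou \cite{BJLO}, who derived Wilson bases with $2^k$ peaks, $1\leq k\leq d$, from suitable tight Gabor frames of redundancy $2^k$. To our knowledge, it has remained open whether for $d\geq2$ there is a bimodal basis that is well localized. Recent work shows that certain lattices of density larger than one carry no Gabor frame with a well-localized window \cite{DLT,CP}. Those obstructions concern Gabor systems over a given lattice and say nothing about general bases.

The purpose of this article is to solve this problem. The answer depends on the position of the second peak (Theorems \ref{main} and \ref{main2}):
\begin{itemize}
\item[$(i)$] For every $d$, the space $L^2(\R^d)$ has a bimodal orthonormal basis that is localized of every order. The two peaks of each element are mirror images in one coordinate hyperplane, which varies with the element.
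\item[$(ii)$] If a Riesz basis is localized of order $s>d$ and its peaks are orbits of a finite group $G\subset O(d)$, then $|G|\geq2^d$. Thus Wilson's choice $P_j=\{\pm\xi_j\}$ is possible only for $d=1$.
\end{itemize}
No lattice structure is assumed in $(ii)$.

Our proof of $(i)$ adapts the method by which Debrouwere and Neyt \cite{DN} represented the spaces $\D_E$ and $\D'_E$ as sequence spaces. They use a Gabor frame to make the function space complemented in a sequence space, the Wexler--Raz relations to obtain the opposite embedding, and the Pe\l czy\'nski decomposition method to conclude. The last step destroys all localization, and by \cite{GM} it has to. We therefore keep track of the complements and only admit isomorphisms that commute with a lattice of time-frequency shifts. Pe\l czy\'nski's infinite sums are then unavailable, but his regrouping of summands survives. Each regrouping uses up some copies of the sequence space and requires a single reflection, and passing to a coarser lattice supplies as many copies as we need.

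For $(ii)$ we deform the basis and compare densities. This strategy was used for Gabor systems in \cite{AFK,GOR}, and the counting argument is that of Landau \cite{L} and Ramanathan and Steger \cite{RS}. The new point is a deformation that acts differently on the different peaks of one function.

Opposite peaks are also characteristic of real-valued curvelets \cite{CD} and of shearlets \cite{GL}. These systems are redundant frames, and it is a well-known question whether the redundancy can be removed without losing localization; a negative result about shearlet scaling functions is due to Houska \cite{H}. In Theorem \ref{curvelet} we answer this question in the plane:
\begin{itemize}
\item[$(iii)$] No Riesz basis of $L^2(\R^2)$ consists of parabolic molecules in the sense of Grohs and Kutyniok \cite{GK}, of a fixed finite order.
\end{itemize}
Here densities are replaced by a Fredholm index. That an index can prevent diagonalization modulo compact operators is the basic observation of Brown, Douglas and Fillmore \cite{BDF}; see \cite{LT} for a related obstruction to localized Wannier bases.

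The paper is laid out as follows. Sections \ref{s-prelim} and \ref{s-mod} contain notation, background, and the language in which the construction is carried out. The main theorems are formulated in Section \ref{s-stat}, together with their first consequences, and are proved in Sections \ref{s-gabor} and \ref{s-deform}. Section \ref{s-curv} deals with parabolic molecules.

\section{Preliminaries}\label{s-prelim}
We write $\D(\R^d)$ for the compactly supported smooth functions, $\langle x\rangle=(1+|x|^2)^{1/2}$, and $\widehat f(\xi)=\int f(x)e^{-2\pi ix\cdot\xi}dx$. Translation and modulation are given by $T_xf(t)=f(t-x)$ and $M_\xi f(t)=e^{2\pi i\xi\cdot t}f(t)$. For $1\leq k\leq d$, the map $R_k$ changes the sign of the $k$-th coordinate in $\R^d$. A family $(f_j)$ is a \emph{Riesz sequence} with bounds $a,b>0$ if $a\|c\|_{\ell^2}^2\leq\|\sum c_jf_j\|_{L^2}^2\leq b\|c\|_{\ell^2}^2$ for all finitely supported $c$, and a \emph{Riesz basis} if it is also complete. A family of points is \emph{relatively separated} if the number of its members in a unit ball is bounded.

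Let $\varphi$ be the Gaussian with $\|\varphi\|_{L^2}=1$, and put $\varphi_z=M_\xi T_x\varphi$ for $z=(x,\xi)$. The short-time Fourier transform $Vf(z)=\langle f,\varphi_z\rangle$ is an isometry from $L^2(\R^d)$ into $L^2(\R^{2d})$. The marginals of $|Vf|^2$ are $|f|^2*|\varphi|^2$ and $|\widehat f|^2*|\widehat\varphi|^2$, and $V(M_\eta f)(x,\xi)=Vf(x,\xi-\eta)$; see \cite{G}. The following form of the counting argument from \cite{L,RS} will suffice.

\begin{lemma}\label{count}
Let $(f_j)$ be a Riesz sequence with lower bound $a$ and closed span $H$, and let $A\subset\R^{2d}$ have finite measure. Then
\[
\dim H\leq|A|+\frac1a\sum_j\int_{\R^{2d}\setminus A}|Vf_j|^2,\qquad \codim H\geq|A|-\frac1a\sum_j\int_A|Vf_j|^2 .
\]
\end{lemma}
\begin{proof}
Let $P$ be the orthogonal projection onto $H$. Since $V$ is an isometry, $\dim H=\int\|P\varphi_z\|^2dz$ and $\codim H=\int(1-\|P\varphi_z\|^2)dz$. Now use that $\|P\varphi_z\|^2$ is bounded both by $1$ and by $a^{-1}\sum_j|Vf_j(z)|^2$.
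\end{proof}

Fix a real even $\gamma\in\D(\R)$ with support in $[-1/2,1/2]$ and $\sum_{k\in\Z}\gamma(x-k/2)^2=2$. Then $\|\gamma\|_{L^2}=1$, and Parseval's identity on intervals of length one gives
\begin{equation}\label{tight}
\sum_{k,m\in\Z}|\langle f,M_mT_{k/2}\gamma\rangle|^2=2\|f\|_{L^2}^2,\qquad f\in L^2(\R).
\end{equation}
For $k\in\Z$ and $m\geq1$ let $w_{k,m}$ be the translate by $k/2$ of $\sqrt2\gamma(x)\cos(2\pi mx)$ if $k+m$ is even, and of $\sqrt2\gamma(x)\sin(2\pi mx)$ if $k+m$ is odd. By \cite{DJJ}, see \cite[Theorem 8.5.1]{G}, these functions and the $T_l\gamma$, $l\in\Z$, form an orthonormal basis of $L^2(\R)$. We use it in the form
\[
\omega_{l,0}=T_l\gamma,\qquad\omega_{l,\pm m}=2^{-1/2}(w_{2l,m}\pm iw_{2l+1,m}),\qquad l\in\Z,\ m\geq1 .
\]
Then $(\omega_{l,m})_{(l,m)\in\Z^2}$ is again an orthonormal basis, and
\begin{equation}\label{wilson}
\overline{\omega_{l,m}}=\omega_{l,-m},\qquad\omega_{l,m}=M_mT_l\phi+M_{-m}T_l\phi',
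\end{equation}
where $\phi,\phi'$ depend on $m$ but range over a finite set of linear combinations of $\gamma$ and $T_{1/2}\gamma$.

\section{Time-frequency modules}\label{s-mod}
\subsection{Definition and examples}
The next notion records the structure that our isomorphisms have to respect.

\begin{definition}
A \emph{module in $d$ variables} is a Hilbert space $\cH$ together with a unitary representation $\rho$ of $\Z^d\times\Z^d$, an antiunitary involution $f\mapsto\overline f$ satisfying $\overline{\rho(l,m)f}=\rho(l,-m)\overline f$, and a linear subspace of \emph{test vectors} that is invariant under both. An \emph{isomorphism} is a unitary operator that commutes with $\rho$ and the involution and maps the test vectors onto the test vectors.
\end{definition}

Finite direct sums are formed componentwise, and $\cH^r$ is the sum of $r$ copies of $\cH$. The Hilbert tensor product of modules in disjoint sets of variables is a module, whose test vectors are the finite sums of tensor products of test vectors. Tensor products distribute over direct sums and respect isomorphisms.

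\begin{examples}
$(i)$ The \emph{sequence module} $\cT$ is $\ell^2(\Z^2)$ with $\rho$ acting by translation and with the involution $(c_{l,m})\mapsto(\overline{c_{l,-m}})$. Its test vectors are the sequences that are finitely supported in $l$ and rapidly decreasing in $m$. We write $\delta$ for the unit vector at the origin.

$(ii)$ For an integer $N\geq1$, the module $\cL_N$ is $L^2(\R)$ with $\rho(l,m)=M_mT_{Nl}$, complex conjugation, and test vectors $\D(\R)$. We set $\cL=\cL_1$. Note that $\cL_N^{\otimes d}$ is $L^2(\R^d)$ with $\rho(l,m)=M_mT_{Nl}$, and that its test vectors belong to $\D(\R^d)$.
\end{examples}

\subsection{Bimodal modules}
\begin{definition}
A module in $d$ variables is \emph{bimodal} if it has an orthonormal basis that is permuted by the involution and whose elements have the form
\[
\rho(l,m)\phi+\rho(l,R_km)\phi',\qquad l,m\in\Z^d,\ 1\leq k\leq d,
\]
with $\phi,\phi'$ in one finite set of test vectors.
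\end{definition}

This property is preserved by isomorphisms and finite direct sums. The module $\cT^{\otimes d}$ is bimodal, as we may take $\phi'=0$, and $\cL$ is bimodal by \eqref{wilson}. It need not pass to tensor products, since the numbers of peaks multiply.

\section{The main results and their first consequences}\label{s-stat}
Our first main result is the existence theorem.

\begin{theorem}\label{main}
Let $d\geq1$ and $N=4d+1$. There are a finite set $\Phi\subset\D(\R^d)$ and an orthonormal basis of $L^2(\R^d)$, invariant under complex conjugation, each element of which has the form
\[
T_{Nl}\big(M_m\phi+M_{R_km}\phi'\big),\qquad l,m\in\Z^d,\ 1\leq k\leq d,\ \phi,\phi'\in\Phi .
\]
In particular, this basis is bimodal and localized of every order.
\end{theorem}

The second one shows that the reflection cannot be the same for all elements if $d\geq2$.

\begin{theorem}\label{main2}
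Let $G$ be a finite subgroup of $O(d)$ and let $s>d$. Suppose that $L^2(\R^d)$ has a Riesz basis that is localized of order $s$ with peaks of the form $P_j=G\xi_j$. Then
\begin{equation}\label{det}
\sum_{g\in G}\det(I+gY)=|G|
\end{equation}
for every real $d\times d$ matrix $Y$. Consequently, $|G|\geq2^d$.
\end{theorem}

We postpone the proofs to Sections \ref{s-gabor} and \ref{s-deform} and first look at real-valued bases.

\begin{corollary}\label{real}
Let $d\geq2$ and $s>d$.
\begin{itemize}
\item[$(i)$] No Riesz basis of $L^2(\R^d)$ is localized of order $s$ with peaks $\{\pm\xi_j\}$.
\item[$(ii)$] No Riesz basis of real-valued functions is bimodal and localized of order $s$.
\item[$(iii)$] There is an orthonormal basis of real-valued functions with at most four peaks that is localized of every order.
\end{itemize}
\end{corollary}
\begin{proof}
$(i)$ Apply Theorem \ref{main2} to $G=\{\pm I\}$.

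$(ii)$ Let $P=\{\alpha,\beta\}$ with $|\alpha|\leq|\beta|$. As $|\xi-\beta|+|\xi+\beta|\geq2\max(|\xi|,|\beta|)\geq|\xi-\alpha|$, we have
\[
\dist(\xi,\{\pm\alpha\})\leq\dist(\xi,P)+\dist(\xi,-P).
\]
For real $\psi_j$ the function $|\widehat\psi_j|$ is even, so \eqref{loc} holds for $-P_j$ as well as for $P_j$. Hence it holds for a pair of opposite points, which contradicts $(i)$.

$(iii)$ In the basis of Theorem \ref{main}, replace each pair $\psi\neq\overline\psi$ by $\sqrt2\operatorname{Re}\psi$ and $\sqrt2\operatorname{Im}\psi$. The peaks are then $\pm m$ and $\pm R_km$.
\end{proof}

\begin{remark}
The number two in Theorem \ref{main} cannot be lowered, by \cite{GM} or by the case $G=\{I\}$ of Theorem \ref{main2}. The bound $2^d$ in Theorem \ref{main2} is attained by tensor products of Wilson bases, and the condition $s>d$ cannot be relaxed to $s=d$ \cite{Bou,GM}. We do not decide whether \eqref{det} is also sufficient, nor whether four peaks are needed in Corollary \ref{real}$(iii)$.
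\end{remark}

\section{The Gabor decomposition of $L^2(\R^d)$}\label{s-gabor}
\subsection{Two complemented embeddings}
As in \cite{DN}, a Gabor frame makes the function space a complemented subspace of the sequence space.

\begin{proposition}\label{frame}
There is a module $\cL'$ such that $\cL\oplus\cL'\cong\cT^2$.
\end{proposition}
\begin{proof}
By \eqref{tight}, the analysis operator
\[
C:\cL\to\cT^2,\qquad Cf=2^{-1/2}\big(\langle f,M_mT_lT_{\varepsilon/2}\gamma\rangle\big)_{(l,m)\in\Z^2,\ \varepsilon\in\{0,1\}},
\]
is an isometry. It commutes with $\rho$, because $M_m$ and $T_l$ commute, and with the involution, because $\gamma$ is real. Since $\gamma\in\D(\R)$, both $C$ and the synthesis operator $C^*$ map test vectors to test vectors. Let $\cL'=\ker C^*$, with the structure inherited from $\cT^2$. Then $(f,c)\mapsto Cf+c$ is an isomorphism, with inverse $c\mapsto(C^*c,c-CC^*c)$.
\end{proof}

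The opposite embedding is obtained in \cite{DN} from the Wexler--Raz relations, that is, from a biorthogonal Gabor system on a sparse lattice. We need an orthonormal system with many windows, and we need to know its orthogonal complement. This complement turns out to be the function space again.

\begin{proposition}\label{wexler}
If $N$ is odd, then $\cL_N\cong\cT^{N-1}\oplus\cL$.
\end{proposition}
\begin{proof}
We identify both sides with $\ell^2(\Z;L^2((0,1);\C^N))$. To $f\in\cL_N$ we assign the sequence
\[
F_l(x)=\big(f(x+Nl),f(x+Nl+1),\ldots,f(x+Nl+N-1)\big),
\]
and to $(c^1,\ldots,c^{N-1},h)\in\cT^{N-1}\oplus\cL$ the sequence
\[
H_l(x)=\Big(\sum_mc^1_{l,m}e^{2\pi imx},\ldots,\sum_mc^{N-1}_{l,m}e^{2\pi imx},h(x+l)\Big).
\]
In both pictures $\rho(l,m)$ shifts the sequence by $l$ and multiplies it by $e^{2\pi imx}$, and the involution is pointwise conjugation. The test vectors are the finitely supported sequences of smooth functions on $[0,1]$ which satisfy, together with all their derivatives,
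\begin{align}
F_l(1)&=\big(F_l^2(0),\ldots,F_l^N(0),F_{l+1}^1(0)\big),\label{glueF}\\
H_l(1)&=\big(H_l^1(0),\ldots,H_l^{N-1}(0),H_{l+1}^N(0)\big),\label{glueH}
\end{align}
respectively. As $N$ is odd, the cyclic permutation $(t_1,\ldots,t_N)\mapsto(t_2,\ldots,t_N,t_1)$ lies in $SO(N)$. Choose a smooth path $O:[0,1]\to SO(N)$ that equals this permutation near $0$ and the identity near $1$. The unitary map given by $H_l(x)=O(x)F_l(x)$ commutes with $\rho$ and with conjugation, and it turns \eqref{glueF} into \eqref{glueH}.
\end{proof}

\subsection{Regrouping the summands}
The key observation is that a module and its complement can share one Wilson basis. In the next lemma the first tensor factor stands for an arbitrary variable $k$.

\begin{lemma}\label{share}
Let $\cN,\cN'$ be modules in the remaining $d-1$ variables such that $\cN\oplus\cN'\cong(\cT^{\otimes(d-1)})^r$. Then $(\cL\otimes\cN)\oplus(\cT\otimes\cN')$ is bimodal.
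\end{lemma}
\begin{proof}
By hypothesis there are test vectors $(u_i,u_i')\in\cN\oplus\cN'$, $1\leq i\leq r$, fixed by the involution, such that the vectors $\rho(\mu)(u_i,u_i')$, $\mu\in\Z^{d-1}\times\Z^{d-1}$, form an orthonormal basis. Let $W:\cT\to\cL$ be the unitary operator with $W\rho(l,m)\delta=\omega_{l,m}$. Applying the unitary operator $(W\otimes I)\oplus I$ to the product basis of $\cT\otimes(\cN\oplus\cN')$, we find that the vectors
\[
\big(\omega_{l,m}\otimes\rho(\mu)u_i,\ \rho(l,m)\delta\otimes\rho(\mu)u_i'\big)
\]
form an orthonormal basis of $(\cL\otimes\cN)\oplus(\cT\otimes\cN')$. By \eqref{wilson}, they are permuted by the involution and equal
\[
\big(\rho(l,m)\otimes\rho(\mu)\big)(\phi\otimes u_i,\ \delta\otimes u_i')+\big(\rho(l,-m)\otimes\rho(\mu)\big)(\phi'\otimes u_i,\ 0).
\]
Only finitely many test vectors occur here.
\end{proof}

For $S\subseteq\{1,\ldots,d\}$ let $\cM_S$ be the tensor product that has the factor $\cL$ in the variables from $S$ and the factor $\cT$ in the others. Thus $\cM_\emptyset=\cT^{\otimes d}$. The following absorption property takes the place of the Pe\l czy\'nski decomposition method.

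\begin{proposition}\label{absorb}
For every $S$ the module $\cM_S\oplus\cM_\emptyset^{2^{|S|}-1}$ is bimodal.
\end{proposition}
\begin{proof}
We use induction on $|S|$, the case $S=\emptyset$ being clear. Let $k\in S$, $S'=S\setminus\{k\}$ and $r=2^{|S'|}$. Separating the variable $k$, we write $\cM_S=\cL\otimes\cN$ and $\cM_{S'}=\cT\otimes\cN$. Proposition \ref{frame}, applied in each variable from $S'$, gives a module $\cN'$ with $\cN\oplus\cN'\cong(\cT^{\otimes(d-1)})^r$. Hence $\cM_\emptyset^r\cong(\cT\otimes\cN')\oplus\cM_{S'}$, and therefore
\[
\cM_S\oplus\cM_\emptyset^{2r-1}\cong\big[(\cL\otimes\cN)\oplus(\cT\otimes\cN')\big]\oplus\big[\cM_{S'}\oplus\cM_\emptyset^{r-1}\big].
\]
The first bracket is bimodal by Lemma \ref{share} and the second by the induction hypothesis.
\end{proof}

It remains to check that there are enough copies of the sequence module.

\begin{proof}[Proof of Theorem \ref{main}]
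We have to show that $\cL_N^{\otimes d}$ is bimodal. Put $n=N-1=4d$. By Proposition \ref{wexler},
\[
\cL_N^{\otimes d}\cong(\cT^n\oplus\cL)^{\otimes d}\cong\cM_\emptyset^{n^d}\oplus\bigoplus_{S\neq\emptyset}\cM_S^{n^{d-|S|}} .
\]
We attach $2^{|S|}-1$ copies of $\cM_\emptyset$ to each copy of $\cM_S$, $S\neq\emptyset$. The number of copies required is
\[
\sum_Sn^{d-|S|}(2^{|S|}-1)=(n+2)^d-(n+1)^d\leq d(n+2)^{d-1}\leq de^{1/2}n^{d-1}\leq n^d .
\]
So $\cL_N^{\otimes d}$ is isomorphic to a finite direct sum of modules that are bimodal by Proposition \ref{absorb}.
\end{proof}

\section{Deformation of localized bases}\label{s-deform}
Throughout this section $G$ and $s>d$ are as in Theorem \ref{main2}, and $(\psi_j)_{j\in J}$ is a Riesz basis with bounds $a,b$ that satisfies \eqref{loc} with $P_j=G\xi_j$. We let $G$ act on $\R^{2d}$ by $g(x,\xi)=(x,g\xi)$ and put $z_j=(x_j,\xi_j)$. The constants $C$ depend only on these data. The formulas for the marginals of $|V\psi_j|^2$ show that
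\begin{equation}\label{moment}
\int_{\R^{2d}}(1+\dist(z,Gz_j))^{2s}|V\psi_j(z)|^2dz\leq C .
\end{equation}

\subsection{The number of basis elements}
We first note that the points $gz_j$, $g\in G$, $j\in J$, are relatively separated. Indeed, by \eqref{moment} there is a radius $r_0$ with the following property. If $Gz_j$ meets the unit ball around $w$, then $\int_A|V\psi_j|^2\geq a/2$, where $A$ is the $r_0$-neighborhood of $Gw$. Since $\sum_j|V\psi_j|^2\leq b$, there are at most $2b|A|/a$ such indices.

Choose a closed ball $B\subset\R^d$ of radius $r$ such that $\dist(gB,hB)\geq2r$ for $g\neq h$. Any sufficiently small ball around a point with trivial stabilizer will do. For $t\geq1$ set
\[
\Omega_t=\{|x|\leq t\}\times tB,\qquad J_t=\{j\in J\mid Gz_j\cap\Omega_t\neq\emptyset\}.
\]
For $j\in J_t$ we choose the representative $\xi_j$ of its orbit so that $z_j\in\Omega_t$. At most $C(1+u)(t+u)^{2d-1}$ of the points $gz_j$ lie within distance $u$ of $\partial\Omega_t$. As $2s>2d$, summation over dyadic values of $u$ gives
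\begin{equation}\label{boundary}
\sum_{j\in J}\sum_{g\in G}(1+\dist(gz_j,\partial\Omega_t))^{-2s}\leq Ct^{2d-1}.
\end{equation}

\begin{lemma}\label{lower}
We have $|J_t|\geq|G||\Omega_t|-Ct^{2d-1}$.
\end{lemma}
\begin{proof}
The closed span of $(\psi_j)_{j\notin J_t}$ has codimension $|J_t|$. Apply the second inequality of Lemma \ref{count} with $A=G\Omega_t$. For $j\notin J_t$, \eqref{moment} gives $\int_A|V\psi_j|^2\leq C(1+\dist(Gz_j,\partial\Omega_t))^{-2s}$, so the error term is controlled by \eqref{boundary}.
\end{proof}

\subsection{Stability under deformation}
Let $Y$ be a real $d\times d$ matrix with $\|Y\|\leq1/2$. For $j\in J_t$ we define
\[
f_j=M_{Y\xi_j}\psi_j,\qquad Z_j=\{(x_j,(g+Y)\xi_j)\mid g\in G\},\qquad\Delta_j(z)=1+\dist(z,Z_j).
\]
Then \eqref{moment} becomes
\begin{equation}\label{moment2}
\int_{\R^{2d}}\Delta_j^{2s}|Vf_j|^2\leq C .
\end{equation}
Moreover,
\begin{equation}\label{sep}
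\dist(Z_j,Z_k)\geq\tfrac12|z_j-z_k|,\qquad j,k\in J_t .
\end{equation}
To see this, note that $|g\xi_j-h\xi_k|\geq|\xi_j-\xi_k|$ for all $g,h\in G$. For $g=h$ this is an equality, and for $g\neq h$ the left-hand side is at least $2rt$. Adding $Y(\xi_j-\xi_k)$ loses at most half of $|\xi_j-\xi_k|$.

\begin{proposition}\label{stable}
There is $\varepsilon\in(0,1/2]$ such that, for $\|Y\|\leq\varepsilon$ and all $t\geq1$, the family $(f_j)_{j\in J_t}$ is a Riesz sequence with lower bound $a/16$.
\end{proposition}
\begin{proof}
Let $c\in\ell^2(J_t)$. For $R\geq1$ put $F_j=1_{\{\Delta_j\leq R\}}Vf_j$. By \eqref{sep} and relative separation,
\[
\sum_{j:\,\Delta_j(z)>R}\Delta_j(z)^{-2s}\leq CR^{2d-2s},\qquad z\in\R^{2d}.
\]
The Cauchy--Schwarz inequality and \eqref{moment2} therefore bound $\|\sum c_j(Vf_j-F_j)\|$ by $CR^{d-s}\|c\|$. We fix $R$, independently of $t$ and $Y$, such that
\begin{equation}\label{tail}
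\Big\|\sum_jc_j(Vf_j-F_j)\Big\|_{L^2}\leq\frac{\sqrt a}8\|c\|\qquad\text{for all }c .
\end{equation}

By \eqref{sep}, $\langle F_j,F_k\rangle=0$ whenever $|z_j-z_k|>4R$. Partition $\R^{2d}$ by a grid of cubes $Q$ of side $K\geq1$, translated uniformly at random. Two points at distance at most $4R$ fall into different cubes with probability at most $8dR/K$. Each $z_j$ has boundedly many such neighbors, and $|\langle F_j,F_k\rangle|\leq b$. So we can fix $K$, independently of $t$ and $Y$, such that
\begin{equation}\label{blocks}
\Big\|\sum_jc_jF_j\Big\|^2\geq\mathbb E\sum_Q\Big\|\sum_{z_j\in Q}c_jF_j\Big\|^2-\frac a4\|c\|^2 .
\end{equation}

Now consider one cube $Q$, and let $\eta$ be the frequency component of its center. For $z_j\in Q$ we have $f_j=M_{Y\eta}M_{\beta_j}\psi_j$, where $\beta_j=Y(\xi_j-\eta)$ satisfies $|\beta_j|\leq CK\|Y\|$. By \eqref{loc},
\[
\|M_{\beta_j}\psi_j-e^{2\pi i\beta_j\cdot x_j}\psi_j\|_{L^2}\leq2\pi|\beta_j|\,\big\||x-x_j|\psi_j\big\|_{L^2}\leq CK\|Y\| .
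\]
Since $Q$ contains at most $CK^{2d}$ of the points $z_j$, it follows that
\[
\Big\|\sum_{z_j\in Q}c_jf_j\Big\|\geq\big(\sqrt a-CK^{d+1}\|Y\|\big)\Big(\sum_{z_j\in Q}|c_j|^2\Big)^{1/2}.
\]
Choose $\varepsilon$ with $CK^{d+1}\varepsilon\leq\sqrt a/8$. Then \eqref{tail} yields $\|\sum_{z_j\in Q}c_jF_j\|^2\geq\frac9{16}a\sum_{z_j\in Q}|c_j|^2$. By \eqref{blocks}, $\|\sum c_jF_j\|\geq\frac12\sqrt a\|c\|$, and a second application of \eqref{tail} gives $\|\sum c_jf_j\|\geq\frac14\sqrt a\|c\|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Let $\|Y\|\leq\varepsilon$ and
\[
A=\bigcup_{g\in G}\{(x,(g+Y)\xi)\mid(x,\xi)\in\Omega_t\}.
\]
For $j\in J_t$ the distance from $Z_j$ to the complement of $A$ is at least $\frac12\dist(z_j,\partial\Omega_t)$. Proposition \ref{stable}, the first inequality of Lemma \ref{count}, \eqref{moment2} and \eqref{boundary} now give
\[
|J_t|\leq|\Omega_t|\sum_{g\in G}|\det(g+Y)|+Ct^{2d-1}.
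\]
We compare this with Lemma \ref{lower} and let $t\to\infty$. As $|\det(g+Y)|=\det(I+g^{-1}Y)$, the polynomial $p(Y)=\sum_g\det(I+gY)$ satisfies $p(Y)\geq|G|=p(0)$ for $\|Y\|\leq\varepsilon$. Each summand $\det g\cdot\det(g^{-1}+Y)$ is affine in every entry of $Y$, so $p$ is harmonic. A harmonic polynomial with a local minimum is constant, which proves \eqref{det}.

Finally, take $Y=I$. We have $\det(I+g)\geq0$ for orthogonal $g$, and the term $g=I$ equals $2^d$. Hence $|G|\geq2^d$.
\end{proof}

\section{Bases of parabolic molecules}\label{s-curv}
We now turn to curvelets and shearlets. For $\nu\geq0$ and $\theta\in\R$ let $L_{\nu,\theta}=\diag(2^\nu,2^{\nu/2})O_{-\theta}$, where $O_{-\theta}$ is the rotation of $\R^2$ by $-\theta$. We call $(\psi_j)_{j\in J}$ a family of \emph{parabolic molecules} if there are $\nu_j\geq0$, $\theta_j\in\R$, $x_j\in\R^2$ and $C>0$ such that
\[
\psi_j(x)=2^{3\nu_j/4}\phi_j\big(L_{\nu_j,\theta_j}(x-x_j)\big)
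\]
and
\begin{equation}\label{molecule}
|\partial^\beta\widehat\phi_j(\zeta)|\leq C\min\big(1,2^{-\nu_j}+|\zeta_1|+2^{-\nu_j/2}|\zeta_2|\big)^7\langle\zeta\rangle^{-7},\qquad|\beta|\leq3 .
\end{equation}
This is the definition of \cite{GK} for one particular finite order, with no restriction on the parameters. It covers curvelets and both band-limited and compactly supported shearlets with enough smoothness and vanishing moments \cite{GK}.

\begin{theorem}\label{curvelet}
No Riesz basis of $L^2(\R^2)$ is a family of parabolic molecules.
\end{theorem}

Some preparation is needed. Suppose that $(\psi_j)$ is such a basis. Put
\[
\zeta=(L_{\nu,\theta}^{t})^{-1}\xi,\qquad r=2^{-\nu}\langle\xi\rangle=\big(2^{-2\nu}+\zeta_1^2+2^{-\nu}\zeta_2^2\big)^{1/2},\qquad v_{\nu,\theta}(\xi)=\frac r{\langle r\rangle\langle\zeta\rangle}.
\]
The right-hand side of \eqref{molecule} is comparable to $v_{\nu_j,\theta_j}^7$. Changing $\nu$ by $O(1)$, and $\theta$ by $O(2^{-\nu/2})$ or by $\pi$, multiplies $L_{\nu,\theta}$ on the left by a matrix that is bounded together with its inverse. This only affects the constant in \eqref{molecule}. We may thus assume that $\nu_j$ is an integer and that $\theta_j\in\Theta_{\nu_j}$, where $\Theta_\nu=[0,\pi)\cap\pi2^{-\lceil\nu/2\rceil}\Z$.

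For fixed $(\nu,\theta)$, the points $y_j=L_{\nu,\theta}x_j$ with $(\nu_j,\theta_j)=(\nu,\theta)$ are relatively separated, with a bound independent of $(\nu,\theta)$. Indeed, the functions $T_{y_j}\phi_j$ form a Riesz sequence with the original bounds, whereas $\{\phi_j\mid j\in J\}$ is relatively compact in $L^2(\R^2)$ by \eqref{molecule}.

\begin{lemma}\label{bessel}
Let $(\chi_j)$ have the same parameters as $(\psi_j)$ and satisfy \eqref{molecule} for $|\beta|\leq2$. For all bounded measurable functions $b_{\nu,\theta}$ on $\R^2$,
\[
\Big\|\sum_jc_jb_{\nu_j,\theta_j}\widehat\chi_j\Big\|_{L^2}\leq C\sup_{\nu,\theta}\|b_{\nu,\theta}v_{\nu,\theta}\|_{L^\infty}\|c\|_{\ell^2}.
\]
\end{lemma}
\begin{proof}
We first show that $\sum_\nu\sum_{\theta\in\Theta_\nu}v_{\nu,\theta}^4\leq C$. Since $|\zeta_2|=2^{-\nu/2}|\xi||\sin(\theta-\arg\xi)|$, the sum $\sum_{\theta\in\Theta_\nu}\langle\zeta_2\rangle^{-2}$ is at most $C(1+2^\nu/|\xi|)$. It is also at most $C2^{\nu/2}$, and hence at most $C(1+1/r)$. As $\langle\zeta\rangle\geq r$, we get $\sum_{\theta}v_{\nu,\theta}^4\leq C\min(r^3,r^{-2})$, which is summable in $\nu$ uniformly in $\xi$.

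Next, fix $(\nu,\theta)$, regard $v=v_{\nu,\theta}$ as a function of $\zeta$, and let $u_{\nu,\theta}=\sum c_j\widehat\chi_j$, the sum running over the indices with these parameters. Let $\phi_j$ now denote the generator of $\chi_j$, and define $h_j$ by $\widehat h_j=v^{-3}\widehat\phi_j$. From $|\partial^\beta(v^{-3})|\leq Cv^{-3-|\beta|}$ we obtain $|\partial^\beta\widehat h_j|\leq C\langle\zeta\rangle^{-2}$ for $|\beta|\leq2$. Thus $\|\langle y\rangle^2h_j\|_{L^2}\leq C$. Since $\sum_j\langle y-y_j\rangle^{-4}\leq C$, Plancherel's theorem and the Cauchy--Schwarz inequality give
\[
\int|u_{\nu,\theta}|^2v_{\nu,\theta}^{-6}d\xi=\Big\|\sum c_jT_{y_j}h_j\Big\|_{L^2}^2\leq C\sum|c_j|^2 ,
\]
with sums over the same indices. The lemma follows by integrating
\[
\Big|\sum_{\nu,\theta}b_{\nu,\theta}u_{\nu,\theta}\Big|^2\leq\Big(\sum_{\nu,\theta}|b_{\nu,\theta}|^2v_{\nu,\theta}^6\Big)\Big(\sum_{\nu,\theta}|u_{\nu,\theta}|^2v_{\nu,\theta}^{-6}\Big).\qedhere
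\]
\end{proof}

Let $U:\ell^2(J)\to L^2(\R^2)$, $Uc=\sum c_j\psi_j$, and let $E_\nu$ be the projection of $\ell^2(J)$ onto the indices with $\nu_j\geq\nu$. We say that a bounded operator $A$ on $L^2(\R^2)$ \emph{matches} a sequence $\alpha\in\ell^\infty(J)$, viewed as a diagonal operator, if $\|(AU-U\alpha)E_\nu\|\to0$ as $\nu\to\infty$. Matching is preserved by linear combinations and norm limits. It is also preserved by products, because
\[
AA'U-U\alpha\alpha'=A(A'U-U\alpha')+(AU-U\alpha)\alpha'.
\]
Let $S$ be the Fourier multiplier with symbol $e^{2i\arg\xi}$.

\begin{lemma}\label{match}
The operators $S^{\pm1}$ match $(e^{\pm2i\theta_j})_j$. Multiplication by $a\in C_0(\R^2)$ matches $(a(x_j))_j$.
\end{lemma}
\begin{proof}
We have $|e^{2i\arg\xi}-e^{2i\theta}|=2^{1+\nu/2}|\zeta_2|/|\xi|$ and $v_{\nu,\theta}\leq2^{-\nu}\langle\xi\rangle/\langle\zeta\rangle$. Treating $|\xi|\geq1$ and $|\xi|<1$ separately, we find $|e^{2i\arg\xi}-e^{2i\theta}|v_{\nu,\theta}\leq C2^{-\nu/2}$. So the first claim follows from Lemma \ref{bessel}.

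Let $X$ be multiplication by one of the two coordinates, and let $p_j$ be this coordinate of $x_j$. As $\|L_{\nu,\theta}^{-1}\|=2^{-\nu/2}$, the functions $\chi_j=2^{\nu_j/2}(X-p_j)\psi_j$ satisfy the hypothesis of Lemma \ref{bessel}. The identity
\[
\big((X\pm i)^{-1}-(p_j\pm i)^{-1}\big)\psi_j=-(X\pm i)^{-1}(p_j\pm i)^{-1}2^{-\nu_j/2}\chi_j
\]
then shows that $(X\pm i)^{-1}$ matches $((p_j\pm i)^{-1})_j$. By the Stone--Weierstrass theorem, the closed algebra generated by these resolvents contains $C_0(\R^2)$.
\end{proof}

We shall use the following planar case of the index theorem \cite{See,AS}. Let $\sigma:\R^2\times\R/2\pi\Z\to SU(2)$ be smooth and equal to $I$ for large $|x|$. Let $A$ be a classical pseudodifferential operator of order zero on $L^2(\R^2;\C^2)$ that equals the identity outside a compact set, and suppose that its principal symbol differs from $\sigma(x,\arg\xi)$ by at most $1/2$. Then $A$ is a Fredholm operator, and its index equals, up to sign, the degree of $\sigma$.

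\begin{proof}[Proof of Theorem \ref{curvelet}]
Choose a smooth map $\sigma:\R^2\times\R/\pi\Z\to SU(2)\cong S^3$ of degree one that equals $I$ outside a small ball. The shift $\theta\mapsto\theta+\pi$ preserves orientation, so $\sigma$ has degree two as a map on $\R^2\times\R/2\pi\Z$. Taking a Fej\'er mean in $\theta$, we find matrix functions $a_q$ with entries in $\D(\R^2)$ such that
\[
\widetilde\sigma(x,\theta)=I+\sum_{|q|\leq q_0}a_q(x)e^{2iq\theta}
\]
satisfies $\|\widetilde\sigma-\sigma\|\leq1/2$ everywhere. The operator $A=I+\sum_qS^qa_q$ is a compact perturbation of a pseudodifferential operator as above with principal symbol $\widetilde\sigma(x,\arg\xi)$. Hence its index is $\pm2$.

On the other hand, the block diagonal operator $\Sigma=(\widetilde\sigma(x_j,\theta_j))_j$ is invertible on $\ell^2(J;\C^2)$. Let $U$ act componentwise and put $K=AU-U\Sigma$. By Lemma \ref{match}, $\|KE_\nu\|\to0$. Furthermore,
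\[
K(I-E_\nu)=\sum_qS^qa_qU(I-E_\nu)-U(\Sigma-I)(I-E_\nu).
\]
The points $x_j$ with $\nu_j<\nu$ are relatively separated, so the last term has finite rank. The operators $a_qU(I-E_\nu)$ are Hilbert--Schmidt, because \eqref{molecule} gives $\|a\psi_j\|_{L^2}\leq C_a\langle x_j\rangle^{-2}$ for $a\in\D(\R^2)$. Thus $K$ is compact, and $A=U\Sigma U^{-1}+KU^{-1}$ has index zero. This contradiction proves the theorem.
\end{proof}

\end{document}
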